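\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\ori}{\mathfrak o}
\newcommand{\Kh}{\operatorname{Kh}}
\newcommand{\rKh}{\widetilde{\operatorname{Kh}}}
\newcommand{\CKh}{\operatorname{CKh}}
\newcommand{\KHI}{\operatorname{KHI}}
\newcommand{\SHI}{\operatorname{SHI}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\In}{I^{\natural}}
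\newcommand{\ee}{\mathsf e}
\begin{document}
\title{Torsion in Khovanov homology detects the unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every nontrivial knot has $2$-torsion in its unreduced
Khovanov homology or $3$-torsion in its reduced Khovanov homology.
Shumakovitch's conjecture therefore holds for every knot without reduced
$3$-torsion, and the unknot is the only knot for which both groups are
torsion-free. We also prove that Khovanov homology is a free module over
$\Z[X]/(X^2)$ only for the unknot. The proofs use Sano's operator $\ee$.
In characteristic three, the product $X\ee$ is null-homotopic, while a
comparison with singular instanton homology shows that $\ee$ is nonzero
for every nontrivial knot.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The Khovanov homology of the unknot is torsion-free. Shumakovitch
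conjectured that every other knot has $2$-torsion in its unreduced
integral Khovanov homology \cite[Conjecture~1]{Shu}, and he proved this
for alternating knots. Asaeda--Przytycki \cite{AP} and
Przytycki--Sazdanovi\'c \cite{PS} found such torsion for most
semi-adequate knots, and Kegel--Manikandan--Mousseau--Silvero \cite{KMMS}
found it for nonfibered positive knots. Cheng \cite{Cheng} recently
treated fibered positive knots, which completes the semi-adequate case.
In another direction, Gujral and Wang \cite{GW} proved the conjecture for
knots with unknotting number one. Each of these arguments starts from a
special diagram or a special unknotting move. To our knowledge, it was not
known that an arbitrary nontrivial knot has torsion of any order in either
the reduced or the unreduced theory.

In this paper, we prove that it does. Knots lie in $S^3$ unless another
manifold is named. We write $\Kh$ and $\rKh$ for unreduced and reduced even
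Khovanov homology, and $h,q$ for the homological and quantum gradings. A
group has \emph{$p$-torsion} if it contains an element of order $p$.

\subsection{Khovanov torsion}
Our main result places no hypothesis on the knot.

\begin{theorem}\label{thm:main}
Let $K$ be a nontrivial knot. Then $\Kh(K;\Z)$ has $2$-torsion or
$\rKh(K;\Z)$ has $3$-torsion.
\end{theorem}

Thus Shumakovitch's conjecture holds for every knot whose reduced homology
has no $3$-torsion. Moreover, a knot is trivial if and only if
$\Kh(K;\Z)$ and $\rKh(K;\Z)$ are both torsion-free. We do not prove the
conjecture in full, since we cannot exclude a knot for which only the second
alternative holds; see Remark~\ref{rem:limit}. For composite knots, the
unreduced theory suffices.

\begin{corollary}\label{cor:composite}
If $K$ is composite, then $\Kh(K;\Z)$ has $2$-torsion or $3$-torsion. In
particular, a knot $J$ is trivial if and only if $\Kh(J\#J;\Z)$ is
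torsion-free.
\end{corollary}

\subsection{The Khovanov module}
A marked point makes $\Kh(K;R)$ a module over $A_R=R[X]/(X^2)$
\cite{K03}. For the unknot, this module is free of rank one. Kronheimer and
Mrowka \cite{KM11} proved that the rank detects the unknot. We show that
freeness does too, with no assumption on the rank.

\begin{theorem}\label{thm:module}
For a knot $K$, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $K$ is the unknot.
\item $\Kh(K;\Z)$ is a free $A_\Z$-module.
\item $\Kh(K;\F_3)$ is a free $A_{\F_3}$-module.
\item $\dim\Kh(K;\F_3)=2\dim\rKh(K;\F_3)$.
\end{enumerate}
\end{theorem}

In contrast, the equality in (iv) holds for every knot over $\F_2$
\cite[Corollary~3.2.C]{Shu}. Theorem~\ref{thm:main} follows by comparing
the two characteristics.

\subsection{The operator $\ee$}
Sano \cite{Sano} defined an $A_R$-linear chain map $\ee$ of bigrading
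$(-2,-4)$ on the Khovanov complex of a knot. It is the counterpart of the
tautological operator $F_2$ of Gorsky--Hogancamp--Mellit \cite{GHM}. We
recall its formula in Section~\ref{sec:kh}. Theorem~\ref{thm:module} rests
on two properties of this operator, which hold for every diagram.

\begin{theorem}\label{thm:null}
The map $X\ee$ is null-homotopic on the unreduced Khovanov complex over
$\F_3$.
\end{theorem}

\begin{theorem}\label{thm:nonzero}
If $K$ is nontrivial, then $\ee$ is nonzero on $\rKh(K;\F_3)$.
\end{theorem}

\subsection{Proof strategy}
For fibered positive knots, Cheng detects torsion by comparing ranks in
homological grading two. A general knot has no preferred grading, and we
use $\ee$ to locate the classes on which $X$ fails to act freely.

The proof of Theorem~\ref{thm:null} is elementary. We write $X\ee$ as the
image of an element of a Koszul complex, modeled on the operator $F_3$ of
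\cite{GHM}. The identity $a^2+ab+b^2=(a-b)^2$ in characteristic three makes
this element a cycle, and hence a boundary.

For Theorem~\ref{thm:nonzero}, we use the spectral sequence of \cite{KM11}
from reduced Khovanov homology to singular instanton homology. The
Alexander grading on instanton knot homology $\KHI(K)$ records the
eigenvalues of an operator $\mu$. We transport $\mu$ to the cube of
resolutions and show that its leading term is a unit multiple of $\ee$.
An instanton counterpart of $\ee$ was asked for in \cite{Sano}. If $\ee$
vanishes over $\F_3$, a parity argument shows that $\mu$ is nilpotent over
$\F_3$. Every Alexander grading of $\KHI(K)$ is then divisible by three.

We exclude this by showing that the top and next-to-top terms of $\KHI(K)$
are both nonzero. For fibered knots, the next-to-top statement is due to
Baldwin--Sivek \cite{BS}, following Baldwin--Vela-Vick \cite{BVV} in
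Heegaard Floer homology. Our argument for general knots uses the
first homology action of curves on a Seifert surface, an idea taken from
Ni \cite{Ni}. Torsion in instanton homology itself is studied in
\cite{BLY}. It does not by itself give Khovanov torsion, because a spectral
sequence can create torsion.

\subsection*{Organization}
Section~\ref{sec:kh} fixes the Khovanov conventions, and
Section~\ref{sec:three} proves Theorem~\ref{thm:null}.
Section~\ref{sec:instanton} recalls the instanton cube and extends it in
the ways we need. Section~\ref{sec:alexander} compares $\mu$ with $\ee$.
Section~\ref{sec:next} treats the next-to-top term, independently of the
preceding sections. Section~\ref{sec:proofs} assembles the proofs.

\section{A review of Khovanov homology}\label{sec:kh}

We recall the module structure and the dot-sliding homotopies. For an
endomorphism $f$ of a complex, $\partial f$ denotes its graded commutator
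with the differential.

\subsection{The reduced and unreduced complexes}
Fix a diagram of $K$ with $N\ge1$ crossings and a marked point $p_0$. Let
$(\CKh(K;R),d)$ be its Khovanov complex \cite{K00}. A point $p$ on the
diagram acts by a chain map $X_p$ of bigrading $(0,-2)$, which multiplies
the label of the circle through $p$ by $X$. With $X=X_{p_0}$, the complex
is free over $A_R$. Its quotient by $X$ is the reduced complex, which we
normalize to lie in even quantum gradings. There is an exact triangle
\[
\cdots\longrightarrow\rKh(K;R)\longrightarrow\Kh(K;R)
\longrightarrow\rKh(K;R)\xrightarrow{\ \beta\ }\rKh(K;R)\longrightarrow\cdots,
\]
where $\beta$ raises $h$ by one.

\begin{lemma}\label{lem:model}
Let $k$ be a field and $V=\rKh(K;k)$. Then $\CKh(K;k)$ is homotopy
equivalent over $A_k$ to $(V\otimes A_k,X\beta)$. In particular,
\begin{equation}\label{eq:dim}
\dim\Kh(K;k)=2\dim\ker\beta\le2\dim\rKh(K;k).
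\end{equation}
Equality holds if and only if $\beta=0$, and if and only if $\Kh(K;k)$ is
free over $A_k$. For a connected sum,
$\beta=\beta_1\otimes1+1\otimes\beta_2$ on $V_1\otimes V_2$, with the usual
Koszul sign.
\end{lemma}

\begin{proof}
Cancel invertible entries of the differential until none remain. The
differential of the resulting free complex is divisible by $X$, so the
complex has the stated form. Its homology is
$\ker\beta\oplus X\coker\beta$, and $X$ acts by the natural map
$\ker\beta\to\coker\beta$. The module is free exactly when this map is
bijective. Since $\beta$ is nilpotent, that means $\beta=0$. Finally, the
complex of a connected sum is the tensor product over $A_k$ of the
complexes of the summands.
\end{proof}

\subsection{Dot-sliding homotopies}\label{subsec:dots}
Orient $K$ and traverse it from $p_0$. We pass through crossings
$c(1),\ldots,c(2N)$, each crossing occurring twice. Choose a point $p_i$ on
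the edge after the $i$th passage, with $p_{2N}=p_0$.

For a crossing $c$, let $\xi_c$ be the sum of the reversed saddle maps
along the edges of the cube in direction $c$, with the same cube signs as
in $d$. These are the homotopies of Batson--Seed \cite{BaSe}. They generate
an exterior algebra and commute with every $X_p$. Set
\[
y_i=(-1)^iX_{p_i},\qquad\theta_i=(-1)^i\xi_{c(i)},\qquad
\Theta_i=\theta_1+\cdots+\theta_i .
\]
The points $p_{i-1}$ and $p_i$ lie on different local arcs in both
resolutions of $c(i)$. A saddle followed by its reverse equals
$X_{p_{i-1}}+X_{p_i}$, and the two dots agree on a single saddle. Hence
\begin{equation}\label{eq:dots}
\partial\theta_i=y_i-y_{i-1},\qquad(y_{i-1}+y_i)\theta_i=0.
\end{equation}
In a planar diagram, the two passages $i,j$ through one crossing have
opposite parity. Therefore
\begin{equation}\label{eq:pairs}
\theta_j=-\theta_i\quad\text{if }c(i)=c(j)\text{ and }i\ne j,
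\qquad\Theta_{2N}=0.
\end{equation}
Define
\begin{equation}\label{eq:e}
\ee=\sum_{i<j}\theta_i\theta_j=\sum_j\Theta_{j-1}\theta_j .
\end{equation}
By \eqref{eq:dots} and \eqref{eq:pairs},
$\partial\ee=\sum_i(y_{i-1}+y_i)\theta_i-2y_0\Theta_{2N}=0$. Thus $\ee$ is an
$A_R$-linear chain map, and it descends to the reduced complex. Up to
conventions, it is the operator of \cite{Sano}. We use only the formula
\eqref{eq:e}, and not its invariance.

\section{The dot action in characteristic three}\label{sec:three}

We lift the homotopies of Subsection~\ref{subsec:dots} to a Koszul
complex in which the second relation of \eqref{eq:dots} is not imposed.

\begin{proof}[Proof of Theorem~\ref{thm:null}]
Let $\Omega$ be the free graded-commutative $\F_3$-algebra on even
generators $y_0,z_c$ and odd generators $\xi_c$, where $c$ runs over the
crossings. Give it the differential with $\partial\xi_c=z_c$ and
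$\partial y_0=\partial z_c=0$. This is the Koszul complex of the regular
sequence $(z_c)$, so it is exact in positive exterior degree. Sending
$y_0$ to $X$, $\xi_c$ to the homotopy of that name, and $z_c$ to
$\partial\xi_c$ defines a map of differential algebras
\[
\Omega\longrightarrow\operatorname{End}(\CKh(K;\F_3)).
\]
Define $\theta_i$ and $\Theta_i$ in $\Omega$ as before, and put
$y_i=y_0+\partial\Theta_i$. These elements map to the operators with the
same names. The identities \eqref{eq:pairs} and the first identity of
\eqref{eq:dots} hold in $\Omega$. Consider
\[
u=\sum_j(y_0+y_{j-1}+y_j)\,\Theta_{j-1}\theta_j\in\Omega .
\]
By the second identity of \eqref{eq:dots}, the image of $u$ is $X\ee$.

Write $s(a,b)=a^2+ab+b^2$, so that $s(b,c)-s(a,c)=(b-a)(a+b+c)$. Then
\begin{align*}
\partial u
&=\sum_j(y_0+y_{j-1}+y_j)
\bigl((y_{j-1}-y_0)\theta_j-(y_j-y_{j-1})\Theta_{j-1}\bigr)\\
&=\sum_j s(y_{j-1},y_j)\theta_j
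-\sum_j\bigl(s(y_0,y_j)\Theta_j-s(y_0,y_{j-1})\Theta_{j-1}\bigr).
\end{align*}
The last sum telescopes to zero, since $\Theta_0=\Theta_{2N}=0$. In
characteristic three, $s(y_{j-1},y_j)=(y_j-y_{j-1})^2=z_{c(j)}^2$. Hence
\[
\partial u=\sum_jz_{c(j)}^2\theta_j=0,
\]
because the two passages through each crossing cancel. As $u$ has exterior
degree two, it is a boundary in $\Omega$. Its image $X\ee$ is
null-homotopic.
\end{proof}

\begin{corollary}\label{cor:free}
If $\Kh(K;\F_3)$ is free over $A_{\F_3}$, then $\ee=0$ on $\rKh(K;\F_3)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:model}, the complex is equivalent to $V\otimes A_{\F_3}$
with zero differential. There $\ee=\ee_0+X\ee_1$, where $\ee_0$ is the map
on reduced homology. Theorem~\ref{thm:null} gives $X\ee_0=0$, so $\ee_0=0$.
\end{proof}

\section{A review of singular instanton homology}\label{sec:instanton}

We follow Kronheimer--Mrowka \cite{KM11} and use their transversality,
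compactness, and gluing results. We need three additions to their cube: a
third vertex in every direction, cap products of low degree, and the flip
symmetry. Coefficients lie in $R=\Z[1/2]$ or an $R$-algebra.

\subsection{The cube of resolutions}
Let $L$ be a small meridian of $K$, and let $\omega$ be a short arc from
$K$ to $L$ ending just before $p_0$. The group $\In(K)$ is the singular
instanton homology of $K\cup L$ for the bundle determined by $\omega$. It
has a relative $\Z/4$ grading, and each bubble lowers the dimension of a
moduli space by at least four.

Along the singular locus, the orbifold $SO(3)$-bundle splits into a line
bundle and a plane bundle. Let $\ori$ be the orientation local system of
the plane bundle. Away from $\omega$ it is the orientation system of the
singular locus, and it changes sign across each endpoint of $\omega$. Thus
$\ori$ is nontrivial on both $K$ and $L$. A reducible connection
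trivializes $\ori$, so all connections on a region containing $L$ are
irreducible.

Enclose the crossings in balls $B_c$ disjoint from $L\cup\omega$. For
$v\in\{0,1,2\}^N$, let $K_v$ have the $v_c$-resolution in $B_c$, where
$v_c=2$ means that the crossing is kept. Let $C_v$ be the complex computing
$\In(K_v)$, and put $C=C_{(2,\ldots,2)}$. For $v\ge u$, there is a skein
cobordism from $K_v$ to $K_u$ with $v_c-u_c$ saddles in $\R\times B_c$. We
use the following facts.

\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} Fix all coordinates but one. The two saddle maps and a
null-homotopy of their composite make $C_2\to C_1\to C_0$ an acyclic
twisted complex \cite[Sections~6--7]{KM11}.
\item\label{I2} The groups $H(C_v)$ for $v\in\{0,1\}^N$, with the signed
saddle maps, form the reduced Khovanov complex of the mirror diagram. Its
homological grading is $h=-|v|$ and its $\Z/4$ grading is $q-h$, up to
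constants \cite[Section~8]{KM11}.
\item\label{I3} Orient these $K_v$ as boundaries of the black regions of a
checkerboard coloring. The Euler class of the plane bundle at a point $p$
acts on $H(C_v)$ as $2X_p$, up to one overall sign
\cite[Sections~3--4]{Xie}.
\end{enumerate}

Call an endomorphism of $T=\bigoplus_{v\in\{0,1,2\}^N}C_v$
\emph{triangular} if it maps each $C_v$ into $\bigoplus_{u\le v}C_u$.

\begin{proposition}\label{prop:cube}
There is a triangular differential $D$ on $T$, homogeneous for a relative
$\Z/4$ grading. It restricts to the cube of \cite{KM11} on $\{0,1\}^N$ and
to the complex of \ref{I1} on each coordinate line.
\end{proposition}

\begin{proof}
Fix $v\ge u$. If $v_c-u_c=1$, the height of the saddle in $\R\times B_c$
gives a one-parameter family of metrics. If $v_c-u_c=2$, we use the
two-parameter family of \cite[Section~7]{KM11}. One parameter is a height.
The other separates the two saddles as it tends to $+\infty$. As it tends
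to $-\infty$, it stretches the neck along a $3$-sphere that encloses a
M\"obius band in the surface. These families vary the metric in disjoint
regions, so we may take their product over all $c$.

Let $M_{vu}$ be the moduli space over this product, with generic
perturbations. Translation acts freely on it, except at constant
trajectories with $v=u$. The component of $D$ from $C_v$ to $C_u$ counts
isolated points of $M_{vu}/\R$.

The codimension-one faces are of two kinds. On a \emph{broken face}, the
solution splits at an intermediate $K_w$. On a \emph{M\"obius face}, one
neck has infinite length. Since $\ori$ is nontrivial on the M\"obius band,
the solution on that piece is irreducible. It comes with a free circle of
gluing parameters, which does not affect the solution outside the neck. As
in \cite[Section~7]{KM11}, such a face has no isolated points. The ends of
the one-dimensional spaces $M_{vu}/\R$ therefore count the terms of $D^2$.

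For signs, regard the values $2,1,0$ as the vertices $(1,1),(0,1),(0,0)$ of
a square, and use the conventions of \cite[Section~6]{KM11} for the cube
$\{0,1\}^{2N}$. The broken faces have the same boundary orientations as in
that cube, and M\"obius faces replace those through an omitted vertex. This
gives $D^2=0$. The grading comes from additivity of the dimension formula
modulo four.
\end{proof}

\subsection{Cap products}
For a set $J$ of crossings, let $Y_J=S^3\setminus\bigcup_{c\notin J}B_c$,
and let $\B_J$ be the configuration space of singular connections on $Y_J$.
Let $T_J$ be the quotient of $T$ spanned by the $C_v$ with $v_c=2$ for all
$c\in J$. The cobordisms defining $T_J$ are products over $Y_J$, so each
solution gives a path in $\B_J$. When $J$ contains all crossings, $T_J=C$,
and we write $\B$ for $\B_J$.

Critical points give a basis of $T_J$. The words \emph{diagonal} and
\emph{off-diagonal} refer to this basis.

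\begin{proposition}\label{prop:cap}
Let $\varphi,\psi$ be cochains of positive degree on $\B_J$. There are
triangular operators $[\varphi]$ for $|\varphi|\le3$ and $[\varphi|\psi]$
for $|\varphi|+|\psi|\le4$ on $T_J$. They are linear in each cochain and
compatible with enlarging $J$. They satisfy
\begin{align}
\partial[\varphi]&=[\delta\varphi]&&(|\varphi|\le2),\label{eq:cap1}\\
\partial[\varphi|\psi]&=[\varphi][\psi]-[\varphi\psi]-[\delta\varphi|\psi]
-(-1)^{|\varphi|}[\varphi|\delta\psi]&&(|\varphi|+|\psi|\le3).\label{eq:cap2}
\end{align}
The off-diagonal entries of $[\varphi]$ are also defined for
$|\varphi|=4$. In those entries, \eqref{eq:cap1} holds for $|\varphi|=3$,
and \eqref{eq:cap2} holds for cocycles with $|\varphi|+|\psi|=4$.
\end{proposition}

\begin{proof}
We apply the usual construction of the module structure on Floer homology
\cite[Section~25]{KM07} to the spaces $M_{vu}$. For $[\varphi]$, restrict
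solutions to $\{0\}\times Y_J$ and evaluate $\varphi$ on the components of
dimension $|\varphi|$. For $[\varphi|\psi]$, restrict to times $t\ge0$ and
$0$, and evaluate $\varphi\times\psi$ on the components of
$M_{vu}\times[0,\infty)$ of dimension $|\varphi|+|\psi|$. We take the
cochains in general position with respect to all these spaces.

The identities come from the boundaries of spaces of one dimension higher.
Breaking before or after all the marked times gives the commutator with
$D$. The face $t=0$ gives $[\varphi\psi]$, and $t=\infty$ gives
$[\varphi][\psi]$. On a M\"obius face, restriction to $Y_J$ forgets the
gluing circle. It factors through a space of smaller dimension, so the face
contributes nothing.

It remains to consider bubbling. The identities in the stated ranges use
components of $M_{vu}$ of dimension at most three, where none occurs. The
last assertion uses components of dimension four. If bubbling occurs there,
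the remaining solution has total dimension at most zero. Every nonconstant
piece has dimension at least one, by translation, so this solution is
constant. Thus $v=u$ and the two critical points agree, and only diagonal
entries are affected.
\end{proof}

\subsection{The flip symmetry}
Let $\chi$ be the flat real line bundle with holonomy $-1$ around the
meridians of $K_v$ and $+1$ around the meridian of $L$. Tensoring with
$\chi$ is the \emph{flip symmetry}; see \cite[Section~2(iv)]{KM93} and
\cite{DS}. It preserves the adjoint connection and reverses the orientation
of the plane bundle along $K_v$.

\begin{lemma}\label{lem:flip}
The flip induces a triangular chain map $\tau$ of $T$. On each $H(C_v)$,
this map is a homogeneous isomorphism that anticommutes with the Euler
classes at points of $K_v$. On $H(C)$, it commutes with the action of every
flip-invariant class in $H^2(\B)$.
\end{lemma}

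\begin{proof}
The bundle $\chi$ extends over the complement of every skein cobordism,
whether orientable or not. Tensoring with it is an isomorphism of singular
bundle data, and identifies $M_{vu}$ with the moduli space for the flipped
perturbations. It changes the chosen orientation of the cobordism from $v$
to $u$ by a sign $\epsilon_{vu}$. Orientations are compatible with
composition, so $\epsilon_{vu}=\epsilon_{vw}\epsilon_{wu}$. Multiplying the
map on $C_v$ by $\epsilon_{(2,\ldots,2)\,v}$ removes these signs.

Now compose with the continuation map back to the original perturbations,
defined using the same families of metrics. The composite is $\tau$. The
last two assertions follow because continuation maps commute with cap
products on homology.
\end{proof}

\section{The Alexander operator on the cube}\label{sec:alexander}

We define an operator on $\In(K)$ whose eigenvalues record the Alexander
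grading. It is a quadratic expression in operators that each involve one
crossing. We transport these to the cube separately and compute the leading
term. The result is the following.

\begin{proposition}\label{prop:divisible}
Suppose that $\ee$ vanishes on the reduced Khovanov homology of the mirror
diagram of $K$ over $\F_3$. Then $\KHI(K,j)=0$ whenever $3\nmid j$.
\end{proposition}

\subsection{The operator and its eigenvalues}
Let $P$ represent the first Pontryagin class of the universal orbifold
bundle over $S^3\times\B$. Let $E$ represent the $\ori$-twisted Euler class
of the plane bundle over $(K\cup L)\times\B$. We choose them so that
$P=E\cup E$ there. Chains are taken in the classifying space of the
orbifold, which has the same $R$-homology as $S^3$.

Since $\ori$ is nontrivial on $K$ and $2$ is invertible,
$H^*(K\times\B;\ori)=0$. Hence $E$ has a primitive $\vartheta$ on
$K\times\B$, unique up to coboundaries. The pair $(P,\vartheta\cup E)$
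defines a canonical class in $H^4((S^3,K)\times\B;R)$. Its slant product
with a Seifert surface is a class in $H^2(\B;R)$. We write $\mu$ for this
class and for the operator it induces on $\In(K)$. It has degree two, and
it is flip-invariant because the flip negates both $E$ and $\vartheta$.

\begin{lemma}\label{lem:eigen}
If $\KHI(K,j)\ne0$ for some $j$ with $3\nmid j$, then $\mu$ is not
nilpotent on $\In(K;\F_3)$.
\end{lemma}

\begin{proof}
Glue the two boundary tori of the exterior of $K\cup L$, matching each
longitude with the other meridian. The result $Y'$ is the closure used to
define $\KHI(K)$. A Seifert surface $\Sigma$, punctured by $L$, closes up
to a surface $\bar\Sigma\subset Y'$. Let $\mu'$ be the operator on
$I^\omega(Y';\C)$ obtained by slanting $p_1$ with $\bar\Sigma$. It is $-4$
times the usual surface operator. By the definition of the Alexander
grading \cite{KM10,KMAlex}, $\mu'$ has the eigenvalue $-8j$.

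The excision cobordism $W$ of \cite[Section~5.4]{KM11} runs from
$(S^3,K\cup L)$ to the disjoint union of $Y'$ and $(S^3,H)$, where $H$ is a
Hopf link. It identifies $\In(K;\C)$ with an eigenspace of an involution of
degree four on the $\Z/8$-graded group $I^\omega(Y';\C)$. The singular locus
of $W$ is $(K\cup L)\times[0,1]$, so the canonical relative class is also
defined on $W$. Relative to $K\times[0,1]$, the surface $\Sigma$ is
homologous to the sum of $\bar\Sigma$ and a disk spanning one component of
$H$. The operator of this disk is zero, since it has degree two and the
Floer group of $H$ has rank one. Therefore excision carries $\mu$ to $\mu'$.

The involution commutes with $\mu'$. Multiplication by $\exp(\pi in/4)$ in
degree $n$ exchanges its two eigenspaces and multiplies $\mu'$ by $\pm i$.
It follows that $\mu$ has an eigenvalue $8j\zeta$ on $\In(K;\C)$, with
$\zeta^4=1$.

Let $\Lambda$ be $\In(K;\Z_{(3)})$ modulo torsion. The characteristic
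polynomial of $\mu$ on $\Lambda$ has the root $8j\zeta$, which is a unit at
three. So $\mu$ is not nilpotent on $\Lambda/3\Lambda$. This space is a
subquotient of $\In(K;\F_3)$.
\end{proof}

\subsection{A local formula}
Choose classifying maps for the universal bundle and its splitting first
over $Y_\emptyset\times\B_\emptyset$, and then extend them over each
$Y_{\{c\}}\times\B_{\{c\}}$. Their pullbacks fit together over
$S^3\times\B$. Pulling back fixed cocycles gives compatible choices of $P$
and $E$ on all these spaces. We define slant products by the shuffle map,
so that they respect cup products.

Let $K_i\subset Y_{\{c(i)\}}$ be the arc from $p_{i-1}$ to $p_i$. Choose a
point $*\in L$ and paths $r_i\subset Y_\emptyset$ from $*$ to $p_i$, with
$r_{2N}=r_0$. Let $\Sigma_i$ be a $2$-chain in $Y_{\{c(i)\}}$ bounded by
$r_{i-1}+K_i-r_i$. Then $\sum_i\Sigma_i$ is homologous to a Seifert surface
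relative to $K$. Since $\ori$ is nontrivial on $L$, the cocycle $E/*$ is
exact on $\B_\emptyset$. Thus $P/*=\delta\kappa_*$ for some $\kappa_*$.

Trivialize $\ori$ at $p_0$ by the orientation of $K$, and transport the
trivialization along $K$. Put
\[
a_i=E/p_i,\qquad\kappa_i=\kappa_*+P/r_i,\qquad
b_i=E/K_i,\qquad\nu_i=P/\Sigma_i .
\]
The cochains $a_i,\kappa_i$ live on $\B_\emptyset$, and $b_i,\nu_i$ live on
$\B_{\{c(i)\}}$. We have $a_{2N}=-a_0$ and $\kappa_{2N}=\kappa_0$. With
suitable sign conventions for the slant product, $\delta a_i=0$ and
\[
\delta b_i=a_i-a_{i-1},\qquad\delta\kappa_i=a_i^2,\qquad
\delta\nu_i=\kappa_i-\kappa_{i-1}-a_{i-1}b_i-b_ia_i .
\]

For any sequence $s_1,\ldots,s_{2N}$, write
$\bar s_i=\sum_{j\le i}s_j-\frac12\sum_js_j$, so that
$\bar s_{2N}=-\bar s_0$. For any bilinear product, summation by parts gives
\begin{equation}\label{eq:parts}
\sum_is_i\cdot a_i=-\sum_i\bar s_{i-1}\cdot(a_i-a_{i-1}).
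\end{equation}
This uses only $a_{2N}=-a_0$. Since $\delta\bar b_i=a_i$, the $\bar b_i$
are the values at the $p_i$ of a primitive of $E$. The class $\mu$ is
therefore represented by
\[
m=\sum_i\nu_i+\sum_i\bar b_{i-1}b_i,
\]
which is closed by \eqref{eq:parts}.

Define operators $x_i,k_i$ on $T$ and $t_i,w_i$ on $T_{\{c(i)\}}$ by
\begin{align*}
x_i&=[a_i],& k_i&=[\kappa_i]+[a_i|a_i],\\
t_i&=[b_i],& w_i&=[\nu_i]-[a_{i-1}|b_i]-[b_i|a_i].
\end{align*}
Proposition~\ref{prop:cap} shows that $\partial x_i=0$, that
$x_i^2-\partial k_i$ is diagonal, and that
\begin{equation}\label{eq:local}
\partial t_i=x_i-x_{i-1},\qquad
\partial w_i=k_i-k_{i-1}-x_{i-1}t_i-t_ix_i .
\end{equation}
All these operators act on $C$. There, \eqref{eq:cap2} and
\eqref{eq:parts} give
\[
\partial\sum_i[\bar b_{i-1}|b_i]
=\sum_iw_i+\sum_i\bar t_{i-1}t_i-[m].
\]
We conclude that $\mu$ is induced by the chain map
\begin{equation}\label{eq:mu}
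\sum_iw_i+\sum_i\bar t_{i-1}t_i:C\longrightarrow C.
\end{equation}

\subsection{Transport to the cube}
For the rest of this section, coefficients lie in $\F_3$. We place $C$ and
the cube inside one larger complex. Let $Z=\bigoplus_JT_J$ be the total
complex of the commuting quotient maps $T_J\to T_{J\cup\{c\}}$. Its
summands are indexed by words of length $N$ in the letters $2',2,1,0$,
where $2'$ in position $c$ means that $c\in J$.

In each position, the letters $\{2'\}$ and $\{1,0\}$ each span a
subcomplex. The quotient by the first is acyclic by \ref{I1}. The quotient
by the second is the cone of an identity map. Suppose that in each position
we allow one of these two sets of letters, or all four letters. We obtain a
subcomplex whose inclusion in $Z$ is a quasi-isomorphism, as one sees by
changing one position at a time and filtering by the others. We use the
following instances.
\[
\begin{array}{c|cc}
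\text{subcomplex}&\text{position }c&\text{other positions}\\ \hline
C&2'&2'\\
Q&1,0&1,0\\
Z_c&2'&\text{any}\\
Q_c&2'&1,0\\
W_c&\text{any}&1,0
\end{array}
\]
Here $Q$ is the cube of \ref{I2}. The inclusions identify $H(Q)$ with
$H(C)=\In(K;\F_3)$, and they define the filtration of $\In(K;\F_3)$ by $h$.

A triangular operator on $T$ acts on all of $Z$, and one on $T_{\{c\}}$
acts on $Z_c$. These actions respect products and $\partial$. Call a map
between subquotients of $W_c$ \emph{filtered} if it does not increase any
coordinate other than $c$. Let $\mathfrak A_c$ consist of the endomorphisms
of $Z$ that preserve $Z_c$, $W_c$, and $Q$, and are filtered on $W_c$. Let
$\mathfrak B_c$ consist of the endomorphisms of $Z_c$ that preserve
$Q_c=Z_c\cap W_c$ and are filtered there.

\begin{lemma}\label{lem:lift}
The restriction $\mathfrak A_c\to\mathfrak B_c$ is surjective and has
acyclic kernel. Consequently, if $\rho\in\mathfrak A_c$ is a cycle whose
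restriction is $\partial f$, then $f$ has a lift $\tilde f$ with
$\partial\tilde f=\rho$.
\end{lemma}

\begin{proof}
All the subcomplexes are spanned by basis elements, so extension by zero
proves surjectivity. An element of the kernel restricts to a filtered map
$W_c\to W_c$ that vanishes on $Q_c$ and preserves $Q$. Let $\mathfrak K$ be
the complex of such maps. The kernel surjects onto $\mathfrak K$, with
kernel $\Hom(Z/(Z_c+W_c),Z)$. This last complex is acyclic because $Z/Z_c$
and $W_c/Q_c$ are.

In turn, $\mathfrak K$ is the kernel of the surjection
\[
\Hom_{\mathrm{filt}}(W_c/Q_c,W_c)\longrightarrow
\Hom_{\mathrm{filt}}(Q,W_c/Q).
\]
Both sides are acyclic, since $W_c/Q_c$ and $W_c/Q$ have acyclic graded
pieces. Thus the kernel of the restriction is acyclic. For the last
assertion, choose any lift $f'$. Then $\rho-\partial f'$ is a cycle in the
kernel, and we correct $f'$ by a primitive in the kernel.
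\end{proof}

\begin{lemma}\label{lem:leading}
The operator $\mu$ is induced by a chain map of $Q$ that lowers $h$ by at
most two. Its component of degree $-2$ acts on the Khovanov complex
$\bigoplus_vH(C_v)$ as $4\ee$.
\end{lemma}

\begin{proof}
\emph{Step 1: Lift the local operators.}
Fix $i$ and write $c=c(i)$. The operators $x_j,k_j$ lie in $\mathfrak A_c$,
and $t_i,w_i$ lie in $\mathfrak B_c$. Lemma~\ref{lem:lift} gives a lift of
$t_i$ with $\partial t_i=x_i-x_{i-1}$. We keep the same names for lifts. Put
\[
\rho_i=k_i-k_{i-1}-x_{i-1}t_i-t_ix_i\in\mathfrak A_c .
\]
Then
\[
\eta_i:=\partial\rho_i=(x_{i-1}^2-\partial k_{i-1})-(x_i^2-\partial k_i)
\]
is a diagonal chain map. It vanishes on $Z_c$, where
$\rho_i=\partial w_i$. By Lemma~\ref{lem:lift}, $\eta_i=\partial\ell_i$ for
some $\ell_i\in\mathfrak A_c$ that vanishes on $Z_c$.

The diagonal entries of $\eta_i$ lie in $\F_3$, so $\eta_i^3=\eta_i$. We
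may therefore replace $\ell_i$ by $\eta_i^2\ell_i\eta_i^2$. Now apply
Lemma~\ref{lem:lift} to the cycle $\rho_i-\ell_i$. It gives a lift of $w_i$
with $\partial w_i=\rho_i-\ell_i$.

\smallskip
\noindent\emph{Step 2: Assemble the lifts.}
Let $\pi=\prod_i(1-\eta_i^2)$. This is a diagonal chain map with
$\pi\ell_i=0$, and it is the identity on $C$. For $v\in\{0,1\}^N$, the map
$\eta_i$ acts on $H(C_v)$ as $x_{i-1}^2-x_i^2$, which is zero by \ref{I3}.
So $\pi$ is also the identity on $H(C_v)$. Set
\[
\tilde\mu=\pi\Bigl(\sum_iw_i+\sum_i\bar t_{i-1}t_i\Bigr)\pi .
\]
We have $\partial\bar t_i=x_i$, $x_{2N}=-x_0$, and $k_{2N}=k_0$. By
\eqref{eq:parts}, the boundary of the expression in parentheses is
$-\sum_i\ell_i$. Hence $\tilde\mu$ is a chain map of $Z$. It preserves $C$
and $Q$, and its restriction to $C$ is \eqref{eq:mu}. Its restriction to
$Q$ therefore induces $\mu$.

\smallskip
\noindent\emph{Step 3: Identify the leading term.}
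On $Q$, the maps $t_i$ and $w_i$ can increase only the coordinate $c(i)$.
Each lowers $h$ by at most one, so $\tilde\mu$ lowers $h$ by at most two.
Let $t_i^+$ be the component of $t_i$ that raises the coordinate $c(i)$ and
fixes the others. The component of $\tilde\mu$ of degree $-2$ acts on
vertex homology as $\sum_i\bar t^{\,+}_{i-1}t_i^+$.

Along $K$, the checkerboard orientation agrees with the orientation of $K$
on alternate edges. By \ref{I3}, we may assume that $x_i=2y_i$ on vertex
homology. Let $s$ be the Khovanov edge map in direction $c(i)$. The part of
the first equation of \eqref{eq:local} that fixes the vertex gives
\[
t_i^+s=2(y_i-y_{i-1})\ \text{ on the source of }s,\qquad
st_i^+=2(y_i-y_{i-1})\ \text{ on its target}.
\]
A merge is surjective and a split is injective, so one of these equations
determines $t_i^+$. By \eqref{eq:dots}, the map $2\theta_i$ satisfies both.
Thus $t_i^+=2\theta_i$. Since $\Theta_{2N}=0$, the leading term is
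$4\sum_i\Theta_{i-1}\theta_i=4\ee$.
\end{proof}

\subsection{A parity argument}
The vanishing of $\ee$ removes the leading term of $\mu$. The flip
symmetry removes the next three.

\begin{proof}[Proof of Proposition~\ref{prop:divisible}]
The map $\tau$ of Lemma~\ref{lem:flip} acts on $Z$ and preserves $C$ and
$Q$. It induces a filtered automorphism of $\In(K;\F_3)$ that commutes with
$\mu$. We first compute it on the page $E_1=\bigoplus_vH(C_v)$.

The group $H(C_v)$ is free of rank one over the algebra generated by the
dots on the unmarked circles. Let $\sigma$ be the automorphism that negates
every dot and fixes the undotted generator. Since $\tau$ anticommutes with
the dots, it is $\sigma$ composed with multiplication by a unit $f$. The
unit is homogeneous modulo four, so its monomials have even numbers of
dots, and it commutes with $\sigma$. In characteristic three, $f^3=\pm1$.
Thus $\tau^3=\pm(-1)^{q/2}$ on each $H(C_v)$. Both $\tau^3$ and
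$(-1)^{q/2}$ commute with the edge maps, all of which are nonzero. The sign
is therefore the same at every vertex.

Normalize the $\Z/4$ grading $n$ so that $n\equiv q-h$ on $E_1$. The page
$E_\infty$ is a subquotient of $E_1$. It is supported where $n+h$ is even,
and $\tau^3$ acts on it by $\pm(-1)^{(n+h)/2}$. Suppose that $\mu\ne0$, and
let $r$ be the largest integer such that $\mu$ raises the filtration by at
least $r$. Then $\mu$ induces a nonzero map of $E_\infty$ that raises $h$
by $r$, shifts $n$ by two, and commutes with $\tau^3$. It follows that
$r\equiv2\pmod4$.

By Lemma~\ref{lem:leading}, $r\ge-2$, and the map of degree $-2$ on
$E_\infty$ is induced by $4\ee$ on $E_2$. This is zero by hypothesis, so
$r\ge2$. The filtration is finite, and hence $\mu$ is nilpotent on
$\In(K;\F_3)$. Lemma~\ref{lem:eigen} completes the proof.
\end{proof}

\section{The next-to-top term}\label{sec:next}

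If $K$ has genus $g$, then $\KHI(K,g)\ne0$ \cite[Proposition~7.16]{KM10}.
This is enough for our purposes unless $3\mid g$. To cover every genus, we
prove the following. Coefficients in this section lie in $\C$.

\begin{proposition}\label{prop:next}
If $K$ has genus $g\ge1$, then $\KHI(K,g-1)\ne0$.
\end{proposition}

\subsection{Sutured groups and surgery maps}
Let $M$ be the exterior of a null-homologous knot in a closed oriented
$3$-manifold, with a Seifert surface $G$. Let $\Gamma_n$ be a pair of
sutures of slope $n\ne0$, where $n=\infty$ is the meridian. The surface $G$
gives a grading of $\SHI(M,\Gamma_n)$ that is symmetric about zero
\cite{Li}. Write $S_n(M,j)$ for the summand in grading $j+(|n|-1)/2$, and
put $S_\infty(M,j)=\KHI(M,j)$. For knots in $S^3$, this is the Alexander
grading used in Lemma~\ref{lem:eigen}; see \cite{BS}.

Maps between these groups are defined up to nonzero scalars, and $\doteq$
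denotes equality up to such a scalar. We use the following results. Several
sources state them for the reversed orientation, which negates the slopes.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If the class of $G$ contains a Seifert surface of genus
less than $j$, then $S_n(M,j)=0$. Mirroring replaces $S_n(M,j)$ by a group
of the same dimension with slope $-n$ \cite{KM10,Li}.

\item\label{S2} For $n\ge1$, there are exact bypass triangles
\begin{gather*}
S_n(M,j+1)\to S_{n+1}(M,j)\to S_\infty(M,j)\to S_n(M,j+1),\\
S_\infty(M,j)\to S_{-n-1}(M,j)\to S_{-n}(M,j+1)\to S_\infty(M,j),
\end{gather*}
by \cite{BS} and \cite[Lemma~2.6]{LYsurg}. For $n\ge2g-j$ and a knot in
$S^3$ of genus $g\ge1$, the group $S_n(M,j)$ is the grading $j$ part of the
$\C[U]$-module $\KHI^-$. The first map of the first triangle induces $U$
\cite{Li}.

\item\label{S3} The graded module $\KHI^-(K_1\#K_2)$ is the derived tensor
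product over $\C[U]$ of $\KHI^-(K_1)$ and $\KHI^-(K_2)$
\cite[Theorem~1.1 and Section~8]{GZ}.

\item\label{S4} Surgeries of slopes $\infty,r,r+1$ on a framed knot in $M$
disjoint from $G$ give an exact triangle \cite{Sca}. On one of the three
terms, which we may choose, the bundle is twisted by the core of the
filling. The maps preserve the grading. They commute with bypass maps and
with surgery maps for disjoint knots.

\item\label{S5} For a framed knot $u$ as in \ref{S4}, let $M_u$ be its
zero-surgery. Let $\rho_u$ and $\lambda_u$ be the untwisted $2$-handle maps
from $M$ to $M_u$ and from $M_u$ to $M$. Then $A_u=\lambda_u\rho_u$ depends,
up to a nonzero scalar, only on $[u]\in H_1(M)$.
\end{enumerate}

For \ref{S5}, the composite cobordism is obtained from a product by surgery
on the loop $u$. Replacing $S^1\times B^3$ by $D^2\times S^2$ imposes
trivial holonomy along $u$. Its map is therefore the first homology action
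of $u$; see \cite[Theorem~7.16]{Don}.

Fix a knot $K\subset S^3$ of genus $g\ge1$ and a large integer $n$. For
every exterior $M$ below, put $S^\pm(M)=S_{\pm n}(M,g)$. The bypass maps
give a composite
\[
\iota:S^+(M)\longrightarrow S_\infty(M,g)\longrightarrow S^-(M).
\]
By \ref{S1} and \ref{S2}, it is an isomorphism whenever the class of $G$
contains a surface of genus at most $g$. For the exterior $M_K$ of $K$, both
$S^\pm(M_K)$ are isomorphic to $\KHI(K,g)\ne0$.

\begin{lemma}\label{lem:trefoil}
Suppose $\KHI(K,g-1)=0$. Let $J_+$ and $J_-$ be the right- and left-handed
trefoils. Then $S^+(M_{K\#J_+})=0$ and $S^-(M_{K\#J_-})=0$.
\end{lemma}

\begin{proof}
The dual knot of the $5$-surgery on $J_+$ is a simple knot in a lens space,
so $\SHI(M_{J_+},\Gamma_5)$ has dimension five \cite{LYheeg}. Its graded
Euler characteristic is $\pm(t^3+t+1+t^{-1}+t^{-3})$ \cite{LYeuler}. Hence
$\KHI^-(J_+,0)=S_5(M_{J_+},0)=0$.

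By \ref{S2}, the generators of a minimal graded free resolution of
$\KHI^-$ form a basis of $\KHI$. For $J_+$, the generator in grading zero
must therefore map to $U$ times the generator in grading one. For $K$,
there are no generators in grading $g-1$. In grading $g$, the tensor
product of the two resolutions is $\KHI(K,g)$ tensored with an acyclic
complex of rank two. The first claim follows from \ref{S3}. For the second,
apply the first to the mirror of $K$ and use \ref{S1}.
\end{proof}

\subsection{Summing with the Borromean knot}
Let $B\subset\#^2(S^1\times S^2)$ be the genus-one fibered knot with
identity monodromy. From now on, $M$ is the exterior of $K\#B$. Let $G$ be
the boundary sum of a genus $g$ Seifert surface $F$ of $K$ with a page of
$B$. Thus $G$ has genus $g+1$. Curves on $G$ are placed on distinct
parallel copies of $G$ and are given the surface framing.

Choose curves $\gamma_1,\gamma_2$ on the page of $B$ that meet once, and
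let $M(r,s)$ be the result of surgery on them with slopes $r,s$. They are
dual to two disjoint spheres in $\#^2(S^1\times S^2)$. Zero-surgery on
either curve compresses its page to a disk, which misses the other curve.
Hence
\[
M(0,\infty)\cong M(\infty,0)\cong M_K\#(S^1\times S^2),\qquad
M(r,0)\cong M(0,r)\cong M_K\quad(r\in\Z).
\]
Surgery of slope $\mp1$ composes the monodromy with a right- or left-handed
Dehn twist, so $M(\mp1,\mp1)=M_{K\#J_\pm}$.

In applying \ref{S4}, we twist the term with slope $\pm1$. The core of that
filling is isotopic to a meridian of $\gamma_i$. It is null-homologous,
because a torus in the exterior of $B$ meets $\gamma_i$ once and misses the
other curve. The twist therefore does not change the groups.

\begin{lemma}\label{lem:inj}
Suppose $\KHI(K,g-1)=0$. Then
\[
\lambda_{\gamma_1}\lambda_{\gamma_2}:S^+(M(0,0))\to S^+(M)
\quad\text{and}\quad
\rho_{\gamma_2}\rho_{\gamma_1}:S^-(M)\to S^-(M(0,0))
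\]
are injective and surjective, respectively.
\end{lemma}

\begin{proof}
Consider the triangles for $\gamma_1$, in which we display only the
manifolds:
\begin{gather*}
M(0,s)\xrightarrow{\lambda_{\gamma_1}}M(\infty,s)\longrightarrow M(-1,s)
\xrightarrow{f_s}M(0,s),\\
M(1,s)\longrightarrow M(\infty,s)\xrightarrow{\rho_{\gamma_1}}M(0,s)
\xrightarrow{f'_s}M(1,s).
\end{gather*}
Summing with $S^1\times S^2$ doubles the dimension of $\SHI$ \cite{Lisum}.
It follows that $f_0=0$ and $f_0'=0$. The same count for $\gamma_2$ shows
that $\lambda_{\gamma_2}$ is injective from $M(0,0)$ to $M(0,\infty)$, and
that $\rho_{\gamma_2}$ is surjective in the opposite direction. It remains
to show that $f_\infty=0$ on $S^+$ and $f'_\infty=0$ on $S^-$.

By Lemma~\ref{lem:trefoil}, $S^+(M(-1,-1))=0$. The triangle for $\gamma_2$
then shows that
$\lambda_{\gamma_2}:S^+(M(-1,0))\to S^+(M(-1,\infty))$ is an isomorphism.
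Since $f_\infty\lambda_{\gamma_2}\doteq\lambda_{\gamma_2}f_0=0$, we obtain
$f_\infty=0$. Similarly, $S^-(M(1,1))=0$, so
$\rho_{\gamma_2}:S^-(M(1,\infty))\to S^-(M(1,0))$ is an isomorphism. Since
$\rho_{\gamma_2}f'_\infty\doteq f'_0\rho_{\gamma_2}=0$, we obtain
$f'_\infty=0$.
\end{proof}

\subsection{Moving the curves}
Let $u$ be a nonseparating curve on $G$. Its copy of $G$ compresses in
$M_u$ to a surface of genus $g$. Thus $\iota$ is invertible for $M_u$, and
it remains invertible after surgery on a curve in another copy of $G$. For
nonseparating curves $u,v$, define maps $S^-(M)\to S^+(M)$ by
\[
\sigma_u=\lambda_u\,\iota^{-1}\rho_u,\qquad
\Pi(u,v)=\lambda_u\lambda_v\,\iota^{-1}\rho_v\rho_u .
\]
By \ref{S4}, we can move $\rho_v$ past $\lambda_u$ and $\iota^{-1}$ in the
product $A_v\sigma_u$. This gives
\begin{equation}\label{eq:symmetric}
A_v\sigma_u\doteq\Pi(u,v)\doteq A_u\sigma_v .
\end{equation}

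\begin{proof}[Proof of Proposition~\ref{prop:next}]
Suppose $\KHI(K,g-1)=0$. Since $S^\pm(M(0,0))\ne0$,
Lemma~\ref{lem:inj} shows that $\Pi(\gamma_1,\gamma_2)\ne0$.

As $g\ge1$, there are curves $\eta_1,\eta_2$ on $F$ that meet once. Orient
them so that $\eta_1\cdot\eta_2=-\gamma_1\cdot\gamma_2$. The classes
$\gamma_1+\eta_1$ and $\gamma_2+\eta_2$ have intersection number zero and
span a summand of $H_1(G)$. They are represented by disjoint simple closed
curves $\gamma_1',\gamma_2'$ whose complement in $G$ is connected. We may
place both on one copy of $G$. Zero-surgery on both then compresses it to a
surface of genus $g-1$. By \ref{S1}, $\Pi(\gamma_1',\gamma_2')=0$.

On the other hand, $K$ lies in $S^3$, so every curve on $F$ is
null-homologous in $M$. Hence $[\gamma_i']=[\gamma_i]$ in $H_1(M)$. Using
\ref{S5} and \eqref{eq:symmetric} alternately, we find
\[
\Pi(\gamma_1,\gamma_2)\doteq A_{\gamma_2}\sigma_{\gamma_1}
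\doteq A_{\gamma_2'}\sigma_{\gamma_1}
\doteq A_{\gamma_1}\sigma_{\gamma_2'}
\doteq A_{\gamma_1'}\sigma_{\gamma_2'}
\doteq\Pi(\gamma_1',\gamma_2')=0.
\]
This is a contradiction.
\end{proof}

\section{The torsion calculation}\label{sec:proofs}

We first detect the unknot with $\ee$, then with the module structure, and
finally with torsion.

\begin{proof}[Proof of Theorem~\ref{thm:nonzero}]
Let $\bar K$ be the mirror of $K$, of genus $g\ge1$. Both
$\KHI(\bar K,g)$ and $\KHI(\bar K,g-1)$ are nonzero, the second by
Proposition~\ref{prop:next}. At least one of $g$ and $g-1$ is not divisible
by three. Proposition~\ref{prop:divisible}, applied to $\bar K$, shows that
$\ee\ne0$ on $\rKh(K;\F_3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:module}]
Clearly (i) implies (ii). If (ii) holds, then $\Kh(K;\Z)$ is torsion-free
and $\Kh(K;\F_3)=\Kh(K;\Z)\otimes\F_3$, which gives (iii).
Lemma~\ref{lem:model} shows that (iii) and (iv) are equivalent. Finally,
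(iii) implies (i) by Corollary~\ref{cor:free} and
Theorem~\ref{thm:nonzero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\Kh(K;\Z)$ has no $2$-torsion. The universal coefficient
theorem and the splitting over $\F_2$ \cite[Corollary~3.2.C]{Shu} give
\begin{equation}\label{eq:rational}
\dim\Kh(K;\Q)=\dim\Kh(K;\F_2)=2\dim\rKh(K;\F_2)\ge2\dim\rKh(K;\Q).
\end{equation}
If also $\rKh(K;\Z)$ has no $3$-torsion, then
\[
\dim\Kh(K;\F_3)\ge\dim\Kh(K;\Q)\ge2\dim\rKh(K;\Q)=2\dim\rKh(K;\F_3).
\]
By \eqref{eq:dim}, equality holds throughout. Theorem~\ref{thm:module}
shows that $K$ is the unknot.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:composite}]
Let $K=K_1\#K_2$ with both summands nontrivial, and suppose that
$\Kh(K;\Z)$ has no $2$-torsion. Put $r_i=\dim\rKh(K_i;\Q)$. By
\eqref{eq:rational} and Lemma~\ref{lem:model}, the rational connecting map
of $K$ vanishes, and hence so do those of $K_1$ and $K_2$. Thus
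$\dim\Kh(K;\Q)=2r_1r_2$ and $\dim\Kh(K_i;\Q)=2r_i$.

Now work over $\F_3$. By \eqref{eq:dim}, $\dim\ker\beta_i\ge r_i$. By
Theorem~\ref{thm:module}, the nilpotent maps $\beta_i$ are nonzero. Choose
homogeneous $v_i$ with $\beta_iv_i\ne0$ and $\beta_i^2v_i=0$. Since
$\beta^2=\beta_1^2\otimes1+1\otimes\beta_2^2$, the element
$\beta(v_1\otimes v_2)$ lies in $\ker\beta$. It does not lie in the
subspace $\ker\beta_1\otimes\ker\beta_2$. Therefore
\[
\dim\Kh(K;\F_3)=2\dim\ker\beta>2r_1r_2=\dim\Kh(K;\Q),
\]
and $\Kh(K;\Z)$ has $3$-torsion.
\end{proof}

\begin{remark}\label{rem:limit}
The second alternative in Theorem~\ref{thm:main} cannot be removed using
the module structure alone. Consider the free $A_\Z$-complex on generators
$a,b,c,c'$ with $da=3b+Xc'$ and $dc=Xb$. Its homology is torsion-free and is
not a free module over $A_{\F_3}$ after reduction modulo three. Its reduced
homology contains $\Z/3$. We know of no knot that behaves in this way. By
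Corollary~\ref{cor:composite}, a nontrivial knot with torsion-free
unreduced homology would have to be prime.
\end{remark}

\end{document}
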